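\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title[Topological stability and expansiveness]{Topological stability and expansiveness on manifolds of dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that a topologically stable homeomorphism of a closed manifold is expansive on its non-wandering set. We prove this for all closed topological four-manifolds, smoothable or not, by an argument that also applies in every higher dimension. In these dimensions, a chain recurrent homeomorphism is therefore topologically stable exactly when it is expansive and has the shadowing property.
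\end{abstract}

\maketitle

\section{Introduction}

A basic problem of stability theory is to show that stable systems must be hyperbolic in some sense. For topological stability, the sufficient conditions are classical. Walters proved that Anosov diffeomorphisms are topologically stable \cite{W1}, and later that every expansive homeomorphism with the shadowing property is so \cite{W2}. Nitecki treated Axiom A diffeomorphisms with strong transversality \cite{N}. This paper concerns the converse direction.

We first recall the definitions. Let $(X,d)$ be a compact metric space and $\HH(X)$ its group of homeomorphisms. We also write $d$ for the uniform distance between maps. An element $f\in\HH(X)$ is \emph{topologically stable} if, given $\epsilon>0$, every $g\in\HH(X)$ close enough to $f$ admits a continuous $h:X\to X$ with $hg=fh$ and $d(h,id)<\epsilon$. It has the \emph{shadowing property} if, given $\epsilon>0$, every sufficiently accurate pseudo orbit stays within $\epsilon$ of some orbit. It is \emph{expansive} on an invariant set $\Lambda$ if
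\[
d_\infty(x,y)=\sup_{i\in\Z}d(f^ix,f^iy)
\]
is bounded away from zero over distinct $x,y\in\Lambda$. We denote the non-wandering and chain recurrent sets by $\Omega(f)$ and $CR(f)$.

A conjecture recorded by Aoki and Hiraide \cite[Remark 2.4.12]{AH} asserts that a topologically stable homeomorphism of a closed topological manifold is expansive on $\Omega(f)$. On the circle it follows from Yano's classification \cite{Y}. For diffeomorphisms, Hurley showed that topological stability allows only finitely many chain components \cite{H}, and Moriyasu showed that the $C^1$ interior of the topologically stable ones satisfies Axiom A and strong transversality \cite{Mo}. Kawaguchi \cite{K}, whose paper is our starting point, showed that the corresponding statement is false on Cantor spaces, where even the identity is topologically stable.

Throughout, $M$ is a closed topological manifold of dimension $n\ge4$. It need not have a smooth structure or a handle decomposition. Our main result is the following.

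\begin{thm}
If $f\in\HH(M)$ is topologically stable, then $f$ is expansive on $\Omega(f)$. Moreover, $\Omega(f)$ is a locally maximal invariant set consisting of finitely many chain components.
\end{thm}

The recurrent dynamics of $f$ thus has the main topological features of an Axiom A system.

\begin{cor}
Let $f\in\HH(M)$ be topologically stable. Then $f$ has finite topological entropy and finitely many periodic points of each period, and $f|_{\Omega(f)}$ has Markov partitions. For small $\epsilon$, the map $h$ in the definition of topological stability is uniquely determined on $CR(g)$.
\end{cor}

Kawaguchi also considered whether topological stability can be expressed through a shadowing property, and whether it is invariant under taking powers and roots. He found a Cantor homeomorphism that is not topologically stable although its cube is \cite[Corollary 1.3]{K}. For chain recurrent homeomorphisms of $M$, we obtain a characterization that rules this out.

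\begin{cor}
Let $f\in\HH(M)$ satisfy $CR(f)=M$, and let $k\ge1$. The following are equivalent.
\begin{itemize}
\item[(1)] $f$ is topologically stable.
\item[(2)] $f$ is expansive and has the shadowing property.
\item[(3)] $f^k$ is topologically stable.
\end{itemize}
\end{cor}

Theorem 1.1 is deduced from two propositions. The first gives Hurley's conclusion without any smoothness.

\begin{prop}
Homeomorphisms with finitely many chain components are dense in $\HH(M)$. Every topologically stable $f\in\HH(M)$ has finitely many chain components.
\end{prop}

\begin{prop}
Let $f\in\HH(M)$ be topologically stable and let $\Lambda$ be a chain component. Then $h_{top}(f|_\Lambda)=h_{top}(f|_\Lambda,\UU)$ for some finite open cover $\UU$ of $M$.
\end{prop}

To prove Proposition 1.2, we perturb $f$ so that nearby orbits become joined by paths of orbits, which every semiconjugacy to $f$ has to collapse. The paths are made by pushing arcs across discs. This also creates new orbits, and we must show that they add almost no entropy. Dimension four is the critical case, since there a disc can meet its iterates in a way that no small perturbation removes. We therefore let points move only along a prescribed family of arcs in the disc.

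Put $I=[0,1]$. A \emph{flat disc} is a set $D=e(I^2\times\{0\})$, where $e:\R^n\to M$ is an open embedding, and its \emph{tracks} are the arcs $e(\{s\}\times I\times\{0\})$. By the next lemma, an orbit that is allowed to slide along tracks generically visits the disc at most twice.

\begin{lem}
Let $D$ be a flat disc. For a residual set of pairs $(g,\Theta)\in\HH(M)^2$, no track of $\Theta D$ meets both $\bigcup_{j>0}g^j\Theta D$ and $\bigcup_{j<0}g^j\Theta D$.
\end{lem}

This general position argument is unavailable in dimensions two and three, and we make no claim about the conjecture there.

Section 2 collects preliminaries. Section 3 proves Lemma 1.1 and a companion lemma, and Section 4 constructs the perturbations. Propositions 1.1 and 1.2 are proved in Sections 5 and 6, and Theorem 1.1 and its corollaries in Section 7.

\section{Preliminaries}

\subsection{{\it Chains and extensions}}

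A \emph{$\rho$-chain} of a continuous map $u$ is a finite or infinite sequence with $d(ux_i,x_{i+1})<\rho$ for all $i$. Finite products carry the maximum metric. We write $\OO(u)$ for the space of bi-infinite orbits of $u$, and $\sigma$ for the shift. Recall that $CR(u)$ depends upper semicontinuously on $u$, that $u$ maps each chain component onto itself and is chain transitive there, and that $u$ and $\sigma|_{\OO(u)}$ have the same number of chain components.

Every homeomorphism of a compact metric space is a factor of a homeomorphism of a zero-dimensional one. We fix a Sturmian subshift $\Xi$. It has zero entropy and no periodic points. All its powers are minimal, so it is chain mixing, and its product with a chain transitive system is chain transitive.

Let $p:X\to\Sigma$ be a continuous equivariant map between compact zero-dimensional systems. Its \emph{mapping cylinder} is obtained from $(X\times I)\sqcup\Sigma$ by identifying $(x,1)$ with $p(x)$. It has dimension at most one, and carries the induced homeomorphism, which preserves the coordinate in $I$.

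\subsection{{\it Topological manifolds}}

Embed $M$ as a neighborhood retract in a Euclidean space, and use the induced metric. To \emph{interpolate} means to interpolate linearly and then retract. The \emph{tracks} of a homotopy $H$ are the sets $H(\{s\}\times I)$. There is a positive function $\omega$, with $\omega(\rho)\to0$ as $\rho\to0$, such that interpolation between $\rho$-close maps has tracks of diameter less than $\omega(\rho)$. All scales $\rho$ below are small enough for this.

We use the following facts.
\begin{itemize}
\item[(M1)] A closed set of dimension at most $k-2$ in a $k$-manifold is nowhere dense and disconnects no connected open set \cite{HW}. Hence paths can be moved off it by arbitrarily small changes, keeping fixed the endpoints that are already off it.
\item[(M2)] If a continuous map $I^n\to M$ sends each pair of opposite faces to disjoint sets, then its image has dimension $n$ by Lebesgue's covering theorem, and so has an interior point \cite{HW}.
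\item[(M3)] If $e,e':\R^n\to\R^n$ are embeddings with the same orientation, then $\phi e=e'$ on $I^n$ for some compactly supported homeomorphism $\phi$ of $\R^n$. This is a standard consequence of the annulus and stable homeomorphism theorems \cite{Ki,Q1}; see \cite{FNOP}.
\item[(M4)] Let $A$ be a flat disc, and let $B$ be a flat disc or a track of one. There is a homeomorphism $\phi$, arbitrarily close to the identity and supported arbitrarily near $A$, such that $\phi A\cap B$ is finite in the first case and empty in the second. This is topological transversality \cite{Q2}, \cite[\S9.5]{FQ}. Smallness follows by applying the relative theorem over a fine cover of bounded order.
\end{itemize}
Also, every continuous map of $M$ close to the identity is onto, because it has mod $2$ degree one on each component.

\subsection{{\it Near-homeomorphisms}}

A \emph{near-homeomorphism} is a uniform limit of homeomorphisms. If $u:M\to M$ is one, then so is the projection $\OO(u)\to M$, $x\mapsto x_0$. This is Brown's theorem \cite{B}, in the form given in \cite{An}; its use in dynamics goes back to Barge and Martin \cite{BM}. If a homeomorphism $\Theta$ is close to this projection, then $\Theta\sigma\Theta^{-1}$ is close to $u$. Thus $u$ is a limit of homeomorphisms conjugate to $\sigma|_{\OO(u)}$, and the following lemma is immediate.

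\begin{lem}
Let $f\in\HH(M)$ be topologically stable and let $\epsilon>0$. Every near-homeomorphism $u$ close enough to $f$ admits a continuous surjection $h:\OO(u)\to M$ with $h\sigma=fh$ and $d(h(x),x_0)<\epsilon$ for all $x$.
\end{lem}

\subsection{{\it Shadowing of symbolic pseudo orbits}}

For a finite set $F\subset M$, let $\Sigma_F(\rho)\subset F^\Z$ be the subshift of $\rho$-chains of $f$. We need a version of Walters' argument \cite{W2} that treats all these chains at once.

\begin{lem}
Let $f\in\HH(M)$ be topologically stable and let $\epsilon>0$. There is $\rho>0$ such that, for every finite $F$, some continuous $r:\Sigma_F(\rho)\to M$ satisfies $r\sigma=fr$ and $d(r(\xi),\xi_0)<\epsilon$ for all $\xi$. In particular, $f$ has the shadowing property, and $\Omega(f)=CR(f)$.
\end{lem}

\begin{proof}
For $a\in F$, choose open embeddings $e_a:\R^n\to M$ with very small disjoint images near $a$, and disjoint closed intervals $J_a\subset(0,1)$. For each pair with $d(fa,b)<\rho$, put
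\[
A_{ab}=e_a(J_b\times I^{n-1}),\qquad B_{ab}=e_b(I\times J_a^{n-1}).
\]
The cubes $fA_{ab}$ are pairwise disjoint, and so are the cubes $B_{ab}$. Choose distinct interior points of all these cubes, and join corresponding points by disjoint arcs of small diameter. Shrink each family toward the chosen points by a small homeomorphism. Inside disjoint neighborhoods of the arcs, carry one shrunken cube to the other using (M3). Then undo the second shrinking.

This gives $\phi\in\HH(M)$ such that $g=\phi f$ maps $A_{ab}$ onto $B_{ab}$ by a diagonal affine map in the given coordinates, reversing the last coordinate if orientation requires it. The distance $d(\phi,id)$ tends to zero with $\rho$, uniformly in $F$. As for a horseshoe, each $\xi\in\Sigma_F(\rho)$ determines a unique point $j(\xi)$ with $g^ij(\xi)\in A_{\xi_i\xi_{i+1}}$ for all $i$, and $j$ is continuous and equivariant. Take $r=hj$, where $h$ is given by stability for $\epsilon/2$.
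\end{proof}

\section{Proof of Lemma 1.1}

We first remove periodic points from a disc.

\begin{lem}
For a flat disc $D$, a residual set of $g\in\HH(M)$ has no periodic point on $D$.
\end{lem}

\begin{proof}
Having no point of period at most $j$ on $D$ is an open condition. Suppose that $g$ satisfies it for $j-1$. Cut $D$ into small rectangles. It suffices to remove the fixed points of $g^j$ from one rectangle $D'$ at a time, by arbitrarily small perturbations.

If $D'$ contains such a point, then $g^{-j}D'$ lies in the chart of $D$, and $D'$ has a neighborhood $B$ with $B,gB,\dots,g^{j-1}B$ disjoint. For $\psi$ supported in $B$, we have $(g\psi)^j=g^j\psi$ on $B$. In the chart, write $g^{-j}(x,0)=(a(x),b(x))\in\R^2\times\R^{n-2}$. Choose a small continuous $v:D'\to\R^{n-2}$ such that $b-v$ is piecewise linear with finitely many zeros. Choose a small $c\in\R^2$ with $x+c\ne a(x)$ at these zeros. The embedding $(x,0)\mapsto(x+c,v(x))$ is a shear followed by a translation, so it extends to a small homeomorphism $\psi$ supported in $B$. Then $g^j\psi$ has no fixed point on $D'$.
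\end{proof}

The next two proofs have a common scheme. A parameter space, divided into vertical lines, is mapped to $M$. Write $a\approx b$ if the images of $a$ and $b$ lie on one orbit of $g$. We shall exclude the following configurations, in which all named points are distinct.
\begin{itemize}
\item[(C0)] The image of $a$ is periodic.
\item[(C1)] $a\approx b\approx c$.
\item[(C2)] $a\approx a'$, with $a,a'$ on one vertical line.
\item[(C3)] $a\approx b$ and $a'\approx b'$, with $a,a'$ on one vertical line.
\end{itemize}
Fix the exponents of $g$ involved and a compact set of candidate tuples. That none of these candidates is realized is an open condition, and countably many such conditions suffice. To prove density, we cover the compact set by finitely many products of small disjoint boxes and treat them in turn. So it is enough to exclude each configuration in one product of small boxes, by an arbitrarily small change.

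\begin{proof}[Proof of Lemma 1.1]
The parameter space is $D$, its vertical lines are the tracks, and the map is $\Theta$. Lemma 3.1 excludes (C0). For the other cases, the boxes are small rectangles in the plane of $D$, and $\Theta$ can be changed near each of them independently.

For (C1), use (M4) to leave finitely many solutions $(a,b)$, and move the third box off the resulting finite set. For (C2), use (M4) to leave finitely many solutions $(a,a')$ in slightly larger boxes, disregarding the tracks. Then precompose $\Theta$ near the first box with a small horizontal translation, so that no solution has $a$ and $a'$ on one track. For (C3), leave finitely many solutions $(a',b')$. The tracks through these points $a'$ meet the box of $a$ in finitely many arcs. By (M4), the box of $b$ can be moved off the relevant iterates of these arcs.

Now suppose that $a,a'$ lie on one track, with $\Theta a=g^j\Theta b$ and $g^{j'}\Theta a'=\Theta b'$ for some $j,j'>0$. Since (C0) is excluded, $a\ne b$ and $a'\ne b'$. If $a=a'$, then also $b\neq b'$, and we have (C1). If $a\ne a'$, we have (C2) or (C3), according to whether $a\approx a'$.
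\end{proof}

Fix a finite atlas of $M$. Let $\RR\subset\HH(M)$ consist of the maps with no periodic point on any triangle with rational vertices in these charts. It is residual by Lemma 3.1.

\begin{lem}
Let $g\in\RR$. Let $S$ be a homeomorphism without periodic points of a locally compact separable metric space $Y$ with $\dim Y\le1$, and let $Y_0$ be closed and invariant. Every continuous $\Phi:Y\times\R\to M$ with
\[
\Phi(Sy,\tau-1)=g\Phi(y,\tau)
\]
can be approximated uniformly on compact sets, without change on $Y_0\times\R$, by another such map with the following property. For each $y\notin Y_0$, the line $\Phi(y,\cdot)$ is injective and meets at most one other line $\Phi(y',\cdot)$ with $y'\notin Y_0$, in at most one point.
\end{lem}

\begin{proof}
The admissible maps form a completely metrizable space. The group $\Z$ acts freely and properly on $(Y\setminus Y_0)\times\R$ through $(y,\tau)\mapsto(Sy,\tau-1)$. We exclude (C0)--(C3), now requiring the named points to lie in distinct $\Z$-orbits.

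Use boxes $K\times J$, with $K\subset Y\setminus Y_0$ compact and $J$ an interval, taking the same $K$ for $a$ and $a'$. Small changes of $\Phi$ on the boxes extend equivariantly, by the Tietze theorem in charts. Apply the appropriate powers of $g$, so that each equation is read in one chart. Since $\dim K\le1$, the maps on the boxes can be approximated by compositions
\[
K\times J\longrightarrow\Gamma\times J\longrightarrow\R^n,
\]
where $K\to\Gamma$ is a map to a finite graph and the second map is piecewise linear. We use the same map $K\to\Gamma$ for $a$ and $a'$.

Taking rational vertices excludes (C0). General position of three two-dimensional polyhedra excludes (C1). For (C2), the differences of the two maps at points with equal $\Gamma$-coordinate form a polyhedron of dimension at most $3$, so a small translation of one map suffices. For (C3), general position leaves finitely many solutions $(a',b')$ in the polyhedra. The corresponding vertical segments in the box of $a$ have one-dimensional image, and we translate the image of the box of $b$ off it.

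Suppose that $(a,b)$ and $(a',b')$ are different pairs of distinct points, with $\Phi a=\Phi b$, $\Phi a'=\Phi b'$, and $a,a'$ on one vertical line. Since (C0) is excluded, distinct points with the same image lie in distinct $\Z$-orbits. So $a=a'$ gives (C1). If $a\ne a'$, these two points lie in distinct $\Z$-orbits because $S$ has no periodic point, and we get (C2) or (C3). Thus each vertical line carries at most one such pair, which is the assertion.
\end{proof}

\section{Perturbations}

\subsection{{\it Cells}}

Fix a compact set $V\subset M$. For $g\in\HH(M)$, put $K(g)=\bigcap_{i\in\Z}g^iV$. Given $N\ge1$, put $o_g(x)=(x,gx,\dots,g^{N-1}x)$. The \emph{width} of a set $Q\subset M^N$ is the larger of the diameters of $\{x_0:x\in Q\}$ and $\{gx_{N-1}:x\in Q\}$. A \emph{$(\rho,N)$-cell} is a connected open set of $\rho$-chains in $M^N$ whose width is less than $\rho/2$. If a product of cells contains an orbit segment, then it is again a cell.

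For fixed $\rho$ and $N$, consider a list $Q_1,\dots,Q_r$ of cells covering $o_g(K(g))$, in which the first $m$ have width less than $\rho/10$. For $x\in K(g)$, put $w(x)=0$ if $o_g(x)$ lies in one of these $m$ cells. Otherwise, let $w(x)$ be the least $\ell$ with $o_g(x)\in Q_\ell$. The function $w$ is upper semicontinuous. We call the list a \emph{light cover of order $m$} if $\int w\,d\nu<1$ for every $g$-invariant probability measure $\nu$ on $K(g)$.

\begin{lem}
Let $(Q_j)$ be a light cover of order $m$ for $g$, and let $Z$ be empty or a flat disc. Suppose that $g_k\in\HH(M)$ satisfy the following.
\begin{itemize}
\item[(1)] $g_k\to g$ uniformly on compact subsets of $M\setminus Z$.
\item[(2)] Every subsequential limit in $M^\Z$ of orbits of the $g_k$ has finitely many terms in $Z$.
\item[(3)] $M$ is covered by a number of $(\rho,1)$-cells of $g_k$ that is bounded in $k$.
\end{itemize}
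Let compact sets $C_j\subset Q_j\cap(M\setminus Z)^N$, $j\le m$, be given. Then, for large $k$, the map $g_k$ has a light cover of order $m$ whose $j$th cell contains $C_j$.
\end{lem}

\begin{proof}
By (M1), each $Q_j\cap(M\setminus Z)^N$ is connected. Exhaust it by an increasing sequence of relatively compact connected open sets $Q_j^k$. If they increase slowly enough, then by (1) they are cells of $g_k$ with the required widths, for large $k$. Append all products of $N$ cells from (3) that contain an orbit segment of $g_k$. The resulting lists cover all orbit segments and have bounded length, so their functions $w_k$ are uniformly bounded.

Suppose that $\int w_k\,d\nu_k\ge1$ along a subsequence. Lift the invariant measures $\nu_k$ to $M^\Z$ and pass to a limit. By (2) and Poincar\'e recurrence, almost every sequence for the limit measure avoids $Z$. By (1), it is an orbit of $g$ in $V$. Hence $\nu_k\to\nu$, where $\nu$ is an invariant measure on $K(g)$ with $\nu(Z)=0$.

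If the orbit of $x\in K(g)$ avoids $Z$, and $x_k\in K(g_k)$ tends to $x$, then $o_{g_k}(x_k)\to o_g(x)$. So $w_k(x_k)\le w(x)$ for large $k$. Skorokhod's representation and Fatou's lemma give $\limsup\int w_k\,d\nu_k\le\int w\,d\nu<1$, a contradiction.
\end{proof}

Taking $Z=\emptyset$ shows that light covers persist under uniformly small perturbations. They also persist under the following perturbations, which are thin but not small.

Let $D=e(I^2\times\{0\})$ be a flat disc none of whose tracks meets both a forward and a backward $g$-iterate of $D$. Let $(s,\tau)\mapsto(s,\psi_s(\tau))$ be a homeomorphism of $\R^2$ supported in a rectangle in the interior of $I^2$, and let $D_0\subset D$ correspond to this rectangle. For $0<t\le1$, define the \emph{push} $\phi_t$ in the chart $e$ by
\[
\phi_t(s,\tau,v)=\bigl(s,\ \tau+\max\{0,1-|v|/t\}(\psi_s(\tau)-\tau),\ v\bigr).
\]
We claim that Lemma 4.1 applies to $\phi_tg$ as $t\to0$, with $Z=g^{-1}D_0$.

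Condition (1) is clear. In a limit of orbits, either $x_{i+1}=gx_i$, or $gx_i$ and $x_{i+1}$ lie on one track of $D_0$. If there were three successive visits to $Z$, the track used at the middle visit would meet both a forward and a backward iterate of $D$. This proves (2).

For (3), write $\phi_t=u_t\phi_1u_t^{-1}$. Here $u_t$ rescales $v$ radially and piecewise linearly, equals $v\mapsto tv$ on $I^2\times\{|v|\le1\}$, and is the identity outside $[-1,2]^2\times\{|v|\le2\}$. The family $(u_t)$ can be taken equicontinuous. Let $B$ run over a fixed fine finite cover of $M$ by connected open sets. Then the sets $g^{-1}u_tB$ and their images $u_t\phi_1B$ are small, uniformly in $t$. This proves (3).

\subsection{{\it Realizing homotopies}}

\begin{lem}
Let $g\in\HH(M)$, and let $P_j:I\to M$ be finitely many paths. Let $H_j:I^2\to M$ be homotopies with $H_j(\cdot,0)=gP_j$ that are stationary at $s=0,1$. Let $\TT$ be the relation of being equal or lying on a common track of some $H_j$. For every $\gamma>0$, there are $g'\in\HH(M)$ and paths $P'_j$ such that
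\[
d(P'_j,P_j)<\gamma,\qquad d(g'P'_j,H_j(\cdot,1))<\gamma,
\]
and every pair $(gx,g'x)$ is within $\gamma$ of $\TT\circ\TT$.

Suppose also that $g$ has a light cover of order $m$, and that finitely many tuples of endpoints of the $P_j$ are marked in its first $m$ cells. Then $g'$ can be chosen with a light cover of order $m$ in which the corresponding tuples of endpoints of the $P'_j$ lie in the cells with the same indices.
\end{lem}

\begin{proof}
We change $g$ and the curves $gP_j$ finitely many times. After each change, $P_j$ denotes the preimage of the current curve under the current map. Each change is either a push or is as small as we wish in terms of everything already chosen. By Lemma 4.1, changes of the second kind preserve the light cover and the marking.

\emph{Step 1.} Perturb $g$ into $\RR$. Extend $H_j$ to $I\times\R$, constantly in $\tau$ outside $I$, and apply Lemma 3.2 to
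\[
\Phi((j,s,i),\tau)=g^iH_j(s,\tau+i),\qquad S(j,s,i)=(j,s,i+1),\qquad Y_0=\emptyset.
\]
After this small change of the $H_j$, each track meets at most one other. Hence $E=\TT\circ\TT$ is now a closed equivalence relation, contained in an arbitrarily small neighborhood of the original $\TT\circ\TT$. We shall use the following consequence of compactness: a composition of a fixed number of relations lying sufficiently near a closed equivalence relation also lies near it.

The tracks near $s=0,1$ are very short. So it suffices to move each curve $H_j(\cdot,0)$ approximately to $H_j(s,\lambda(s))$, where $\lambda:I\to I$ vanishes near $0,1$ and equals $1$ outside slightly larger neighborhoods. Using a partition of unity, divide this motion into finitely many stages. In each stage, a function $\lambda_-$ is replaced by a function $\lambda_+$ that differs from it only on a compact subset of the interior of an interval $J$. Both graphs over $J$ lie in a rectangle that $H_j$ maps into a chart. It suffices to perform one stage so that the error in the outgoing curve, and the distance of the displacement pairs from $E$, are small when the error in the incoming curve is small.

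\emph{Step 2.} Let $\beta$ be the incoming curve. In the chart, add $\beta(s)-H_j(s,\lambda_-(s))$ to $H_j(s,\tau)$. Approximate the result by a generic smooth map $F$ of a slightly larger rectangle. Since $n\ge4$, we may take $F$ to be an immersion with finitely many double points and no triple point. We may also assume that the preimages of the double points lie on distinct vertical lines and avoid the graphs of $\lambda_\pm$. After an arbitrarily small change, $\beta(s)=F(s,\lambda_-(s))$ on $J$.

The tracks of $F$ generate a closed equivalence relation $E_F$ whose nontrivial classes consist of at most two tracks. Thus $E_F$ lies near $E$. Subdivide the stage again, so that each substage takes place in the interior of a rectangle near which $F$ is an embedding. Choose all intermediate graphs to avoid the preimages of the double points. The image of each such rectangle is a flat disc $D$, whose tracks lie in tracks of $F$. A push, with a smaller disc $D_0\subset D$ as above, performs the substage.

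\emph{Step 3.} Before each push, use Lemma 1.1 to change $g$ slightly and to replace $F$ and the moving curve by their images under a small homeomorphism $\Theta$, so that $D$ satisfies the condition on tracks. Over $J$, the moving curve meets $D_0$ only along the intended graph, because it avoids the double points. By (M1), move the rest of this curve, and all the other curves, off $D_0$. In particular, the endpoints of the $P_j$ now avoid $g^{-1}D_0$.

For small $t$, replacing $g$ by $\phi_tg$ performs the substage exactly and leaves the other curves unchanged. It preserves the light cover and the marking, by Lemma 4.1. The graph of $\phi_t$ lies as near $E_F$ as we wish, and the number of substages was fixed beforehand. This completes the stage. The pushes do not change the $P_j$, so the total change of these paths is as small as we wish.
\end{proof}

The first assertion of Lemma 4.2 also holds for homotopies that move the endpoints. Indeed, prolong each path by constant pieces, over which the homotopy tapers off along its end tracks, and restrict afterward.

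\subsection{{\it An iteration scheme}}

We shall apply Lemma 4.2 infinitely often. To keep control in the limit, all homotopies used at one stage are chosen near a compact family that is fixed in advance.

A \emph{$\rho$-model} for $g\in\RR$ consists of a compact metric space $Y$ with $\dim Y\le1$, a homeomorphism $S$ of $Y$ without periodic points, a closed invariant set $Y_0$, and a continuous map $\Psi:Y\to M$. We require $d(g\Psi,\Psi S)<\rho$, and $g\Psi=\Psi S$ on $Y_0$.

\begin{lem}
Given a $\rho$-model, one can change $\Psi$ off $Y_0$ and find the following.
\begin{itemize}
\item[(1)] A homotopy $A$ from $g\Psi$ to $\Psi S$ that is stationary on $Y_0$.
\item[(2)] A closed equivalence relation $E$ on $M$, whose classes have diameter at most $2\omega(\rho)$, such that each track of $A$ lies in one class.
\end{itemize}
Moreover, every sequence $(x_i)_{i\in\Z}$ with $(gx_i,x_{i+1})\in E$ for all $i$ can be cut at no more than $14$ places so that each piece is a segment of a $g$-orbit or of a sequence $(\Psi S^iy)$.
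\end{lem}

\begin{proof}
Start with the interpolating homotopy $A$, and put $\Phi(y,i+\tau)=g^{-i-1}A(S^iy,\tau)$ for $i\in\Z$ and $\tau\in I$. Apply Lemma 3.2, and redefine $\Psi(y)=\Phi(y,0)$ and $A(y,\tau)=g\Phi(y,\tau)$. Each nondegenerate track meets at most one other. So $E=\TT\circ\TT$, formed from the tracks of $A$, satisfies (2).

Given $(x_i)$, put $z_i=g^{-i}x_i$. Call the step $i$ a jump if $z_i\ne z_{i+1}$. At a jump, both points lie in one segment $\Phi(y,[i,i+1])$ with $y\notin Y_0$, or in two such segments that meet. Therefore all jumps take place on one line, or on one pair of crossing lines.

Cut at the steps $i$ for which the crossing point has a parameter in $[i,i+1]$. There are at most four. Consider two successive jumps $i<i'$ in one of the at most five remaining intervals. The point $z_{i+1}=z_{i'}$ belongs to both their segments and is not the crossing point. By injectivity, the jumps are on the same line, $i'=i+1$, and $x_{i+1}=\Psi S^{i+1}y$. So the jumps in this interval are consecutive. Cutting also at the first and last of them, when these exist, proves the assertion.
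\end{proof}

We always modify models in this way. Put $G=\{(x,x'):(gx,x')\in E\}$, and call the sequences in Lemma 4.3 \emph{$G$-orbits}. A continuous map $u:M\to M$ is \emph{$\mu$-adapted} if its graph lies in the open $\mu$-neighborhood of $G$, and every pair $(\Psi y,\Psi Sy)$ lies in the open $\mu$-neighborhood of its graph. This condition is open, and for small $\mu$ it implies $d(u,g)<3\omega(\rho)$.

Adapted homeomorphisms exist for every $\mu$. To obtain one, apply Lemma 4.2 to the constant paths at $\Psi y$, for $y$ in a fine finite net, with the homotopies
\begin{equation}\label{net}
(s,\tau)\longmapsto A(y,\tau\sin\pi s).
\end{equation}

\begin{lem}
Let $\mathsf P(\rho)$ be open properties of homeomorphisms, and let $\mathsf Q(\theta)$ be properties of continuous maps. Suppose that, for each small $\rho$, every $g\in\RR$ with $\mathsf P(\rho)$ has a $\rho$-model such that:
\begin{itemize}
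\item[(I)] for every $\theta>0$, there is $\mu>0$ such that all $\mu$-adapted maps have $\mathsf Q(\theta)$;
\item[(II)] for all $\mu,\rho'>0$, some $\mu$-adapted homeomorphism has $\mathsf P(\rho')$.
\end{itemize}
Then every homeomorphism with $\mathsf P(\rho)$ is within $7\omega(\rho)$ of a near-homeomorphism having $\mathsf Q(1/k)$ for all $k\ge1$.
\end{lem}

\begin{proof}
Put $\rho_1=\rho$, and perturb the given map by less than $\omega(\rho)$ to $g_1\in\RR$ with $\mathsf P(\rho_1)$. Given $g_k$ and its model, choose $\mu_k$ by (I) for $\theta=1/k$, so small that $\mu_k$-adapted maps are within $3\omega(\rho_k)$ of $g_k$. Next choose $\rho_{k+1}$ with
\[
\omega(\rho_{k+1})<\min\{\omega(\rho_k)/2,\ \mu_k/12\}.
\]
By (II) and openness, there is a $(\mu_k/2)$-adapted $g_{k+1}\in\RR$ with $\mathsf P(\rho_{k+1})$. The $g_k$ converge uniformly to a map $u$ with $d(u,g_{k+1})\le6\omega(\rho_{k+1})<\mu_k/2$. Thus $u$ is $\mu_k$-adapted to the $k$th model for every $k$.
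\end{proof}

\section{Proof of Proposition 1.1}

\begin{proof}[Proof of Proposition 1.1]
Call two points $\rho$-equivalent if each can be reached from the other by a $\rho$-chain of positive length. The classes are open, so finitely many meet the chain recurrent set. Fix a homeomorphism and a small initial scale, and let $m$ be the number of these classes. For a continuous map $u$, let both $\mathsf P(\rho)$ and $\mathsf Q(\rho)$ mean that at most $m$ classes of $\rho$-equivalence meet $CR(u)$. This property is open, by upper semicontinuity of $CR$. We verify the hypotheses of Lemma 4.4.

Let $g\in\RR$ have $\mathsf P(\rho)$. Take a zero-dimensional extension $\pi:(X,T)\to(CR(g),g)$, and a locally constant $a:X\to M$ very close to $\pi$. Add finitely many connecting $\rho$-chains to $a(X)$. Then each sequence $p(x)=(a(T^ix))_i$ belongs to a subshift $\Sigma$ of $\rho$-chains that is a union of at most $m$ irreducible subshifts of finite type.

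Let $Y$ be the product of $\Xi$ with the mapping cylinder of $p$, and let $Y_0$ be the level $0$. Define $\Psi$ by interpolation from $\pi$ to $a$, and by $\xi\mapsto\xi_0$ on $\Sigma$. This is a $\rho$-model. If a point below level $1$ is recurrent, then so is every point of its cylinder arc, and this arc lies in one chain component. Hence the recurrent points of $Y$ lie in at most $m$ chain components.

Fix $\theta>0$. Let $W$ be the open $\theta/3$-neighborhood of the set of pairs $(\Psi y,\Psi Sy)$ with $y$ recurrent. By Lemma 4.3, every $G$-orbit eventually follows a $g$-orbit or a sequence $(\Psi S^iy)$. Since minimal sets of $g$ lift to $Y_0$, in either case it has a consecutive pair in $W$. By compactness, the same holds for every bi-infinite orbit of a $\mu$-adapted map $u$, if $\mu<\theta/3$ is small enough.

Thus each chain component of $u$ contains a point $x$ for which $(x,ux)$ is $\theta/3$-close to $(\Psi y,\Psi Sy)$, with $y$ recurrent. By adaptedness, every $y\in Y$ has some point $x\in M$ with this closeness property. Replacing the terms of a sufficiently fine chain in $Y$ by such points gives a $\theta$-chain of $u$. Therefore $u$ has $\mathsf Q(\theta)$. This proves (I), and (II) follows because adapted homeomorphisms exist.

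Lemma 4.4 gives a near-homeomorphism, close to the initial map, with at most $m$ chain components. By Section 2.3, it is a limit of homeomorphisms with at most $m$ chain components. This proves density.

A topologically stable $f$ is consequently a factor of a homeomorphism with finitely many chain components. A factor map sends each chain component into a chain component, and the preimage of each chain component of $f$ contains a minimal set. So $f$ has finitely many chain components.
\end{proof}

Let $f$ be topologically stable and let $\Lambda$ be a chain component. Choose a compact neighborhood $V$ of $\Lambda$ that misses the other components. A full orbit in $V$ has both limit sets in $\Lambda$, and so lies in $\Lambda$. Hence
\begin{equation}\label{iso}
\Lambda=\bigcap_{i\in\Z}f^iV.
\end{equation}
In particular, $f|_\Lambda$ has the shadowing property.

\section{Proof of Proposition 1.2}

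We first show that stability forces a family of pseudo orbits with small ends to be small throughout. The use of cubes resembles the standard lower bounds for mean dimension \cite{LW}.

\begin{lem}
Let $f\in\HH(M)$ be topologically stable. For every $\eta>0$, there is $\theta>0$ with the following property. Let $z^0,\dots,z^k$ be finite $\theta$-chains of the same length, each $\theta$-close to the next, whose initial and terminal points are $\theta$-close to those of $z^0$. If $z^0$ is an orbit segment in $CR(f)$, then $d(z^0,z^k)<\eta$.
\end{lem}

\begin{proof}
Suppose that the conclusion fails for a very small $\theta$. Interpolate the chains to obtain paths $\alpha_i$ from $z_i^0$ to $z_i^k$. Replace the first path by the constant path at $p=z^0_0$, and append constant paths along a $\theta$-chain returning to $p$. We get paths $\alpha_0,\dots,\alpha_m$ with
\[
\alpha_0=\alpha_m\equiv p,\qquad d(f\alpha_i,\alpha_{i+1})<\theta',
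\]
where $\theta'\to0$ as $\theta\to0$. After a small change, the paths with $0<i<m$ avoid the closure of a small neighborhood $W\cong\R^n$ of $p$, and the endpoints of some $\alpha_a$ are more than $3\eta/4$ apart.

Apply Lemma 4.2, with moving endpoints, to the interpolations from $f\alpha_i$ to $\alpha_{i+1}$. At the cost of a perturbation of size less than $3\omega(\theta')$, it makes the errors arbitrarily small and changes the paths arbitrarily little. Repeat this with rapidly decreasing errors. In the limit, we obtain a near-homeomorphism $u$ and a path $\alpha$ with $u^i\alpha$ arbitrarily close to $\alpha_i$ for $0\le i\le m$. The same closeness holds for a homeomorphism $g$ near $u$, and we may assume $d(g,f)<4\omega(\theta')$.

Approximate $\alpha$ by a smooth embedded arc in $W$ and thicken it slightly. This gives an embedding $e:\R^n\to W$ with $g^me(\R^n)\subset W$, such that $g^ie(x)$ is close to $\alpha_i(x_1)$ for $x\in I^n$ and $0\le i\le m$. By (M3), there is $\phi$ supported in $W$ with $\phi g^me=eR$ on $I^n$. Here $R(x)$ is $(x_2,\dots,x_n,x_1)$ or $(x_2,\dots,x_n,1-x_1)$, according to orientation. The intermediate images of the cube avoid $W$. So $\tilde g=\phi g$ satisfies $\tilde g^me=eR$ on $I^n$.

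For small $\theta$, stability gives $h$ with $h\tilde g=fh$ and $d(h,id)<\eta/4$. If $x_j=0$ and $x'_j=1$, then $e(x)$ and $e(x')$ are more than $\eta/2$ apart after $(j-1)m+a$ iterates of $\tilde g$. Hence $he(x)\ne he(x')$. By (M2), $he(I^n)$ contains a nonempty open set, and $f^{2nm}$ is the identity on it because $R^{2n}=id$. A pseudo orbit of $f^{2nm}$ that drifts slowly inside this open set cannot be shadowed. This contradicts Lemma 2.2.
\end{proof}

For a continuous self-map $u$ of a compact metric space and $L\ge1/\theta$, call two $L$-tuples \emph{$\theta$-linked} if they are joined by a finite sequence of $L$-tuples such that:
\begin{itemize}
\item each tuple is $\theta$-close to the next;
\item each pair of adjacent coordinates of each tuple is within $\theta$ of the graph of $u$;
\item every tuple is $\theta$-close to the first one in its first and last $\lceil1/\theta\rceil$ coordinates.
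\end{itemize}

\begin{lem}
Let $(Y,S)$ be the mapping cylinder of a factor map $p:(X,T)\to\Sigma$, where $\Sigma$ is a subshift of entropy less than $b'$. For every $\gamma>0$ and all large $N$, the orbit segments of $S$ of length $N$ split into at most $e^{b'N}$ classes of pairwise $\gamma$-linked tuples.
\end{lem}

\begin{proof}
Take a large integer $R>1/\gamma$ and a fine finite partition of $X\times I$. Classify $(x,s)$ by the word $p(x)_{[0,N)}$, and by the atoms containing $(T^ix,s)$ for the times $i$ within $2R$ of either end. The number of classes is at most a constant times the number of words of length $N$.

Let $\lambda_i$ be $0$ within $R$ of the ends, $1$ at distance at least $2R$ from them, and linear in between. Deform the orbit segment of $(x,s)$ through the tuples
\[
\bigl(T^ix,\ s+t\lambda_i(1-s)\bigr)_{0\le i<N},\qquad t\in I.
\]
The ends stay fixed, and the errors in the orbit equation tend to zero as $R\to\infty$. At $t=1$, the tuples arising from two members of a class are close. Near the ends this follows from the choice of atoms. Elsewhere, their coordinates are points of $\Sigma$ that agree on a long central word. Discretizing $t$ gives the link.
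\end{proof}

The next lemma is the main perturbation result. It does not assume stability.

\begin{lem}
Let $f\in\HH(M)$, let $V\subset M$ be compact, and let $b>0$. Suppose that, for some $N$, fewer than $e^{bN}$ $(\rho,N)$-cells cover $o_f(K(f))$. Then there is a near-homeomorphism $u$ with $d(u,f)\le7\omega(\rho)$ that has the following property for arbitrarily small $\theta$.
\begin{itemize}
\item[$\mathsf Q(\theta)$:] For some $L\ge1/\theta$, the tuples $(x_0,\dots,x_{L-1})$ with $x\in\OO(u)\cap V^\Z$ split into at most $e^{bL}$ classes of pairwise $\theta$-linked tuples.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathsf P(\rho)$ be the hypothesis on $f$. It is open, since the cells can be shrunk to relatively compact ones and $K(\cdot)$ is upper semicontinuous. We apply Lemma 4.4. Let $g\in\RR$ have $\mathsf P(\rho)$, with cells $Q_1,\dots,Q_c$ of length $N_0$. If $K(g)$ is empty, the empty model suffices. Otherwise, choose $b'$ with $N_0^{-1}\log c<b'<b$.

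\emph{The model.} Let $(X,T)$ be the product of a zero-dimensional extension of $g|_{K(g)}$, the cycle $\Z/N_0\Z$, and $\Xi$. Let $\pi:X\to K(g)$ be the factor map. On the points of phase $0$, choose a locally constant label $j(x)$ with $o_g(\pi x)\in Q_{j(x)}$. Choose also paths in $Q_{j(x)}$ from $o_g(\pi x)$ to a fixed base point of that cell, depending continuously on $x$. This is possible locally, and hence globally because $X$ is zero-dimensional. For $0\le i<N_0$, let $\Psi(T^ix,\cdot)$ be the $i$th coordinate of this path.

Let $p(x)$ record, at each time, the phase, the label of the current block, and the Sturmian symbol. The subshift $p(X)$ has entropy less than $b'$ and no periodic point. The map $\Psi$ descends to the mapping cylinder $Y$ of $p$. The inequality $d(g\Psi,\Psi S)<\rho$ holds inside blocks because cells consist of $\rho$-chains, and between blocks because their widths are less than $\rho/2$. With $Y_0=X\times\{0\}$, we have a $\rho$-model satisfying $\Psi(Y_0)=K(g)$.

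\emph{Condition \textup{(I)}.} Given $\theta$, take $\gamma$ small in terms of $\theta$ and $\Psi$, and take $N$ from Lemma 6.2. Consider a $G$-orbit contained in $V$, and divide $[0,kN)$ into blocks of length $N$. By compactness, a block lying far from both ends of a $g$-orbit segment in $V$ is close to an orbit segment in $K(g)$. So Lemma 4.3 gives a constant $C$, independent of $k$, such that all but at most $C$ blocks are $\theta/10$-close to $\Psi$-images of orbit segments of $S$. Call these blocks good. For fixed $k$ and sufficiently small $\mu<\theta/5$, compactness gives the same statement, with $\theta/5$, for every orbit in $V$ of every $\mu$-adapted map $u$.

Record the positions of the bad blocks, the atoms of a fixed partition of mesh less than $\theta/5$ visited in them, and the class from Lemma 6.2 of each good block. The number of records is $O(k^Ce^{b'kN})$. We fix $k$ so large that it is at most $e^{bkN}$.

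Two segments with the same record are linked as follows. In the first, replace the good blocks by their approximating $\Psi$-images. Deform these through the $\Psi$-images of the links from Lemma 6.2. Finally, pass to the second segment, which is now $\theta/5$-close. Adjacent pairs inside good blocks stay near the graph of $u$, by adaptedness. All other adjacent pairs stay near those of the first segment, because the links move the ends of blocks very little. For the same reason, the condition on the two ends holds. Thus $u$ has $\mathsf Q(\theta)$.

\emph{Condition \textup{(II)}.} Given $\mu$ and $\rho'$, take $\gamma$ very small. Take $N$ so large that Lemma 6.2 applies and
\begin{equation}\label{room}
1+\log(e^{b'N}+1)<bN.
\end{equation}
Cover $o_g(K(g))$ by $m$ $(\rho',N)$-cells of width less than $\rho'/10$, the $l$th of which contains $o_g(\Psi y_l)$ for some $y_l\in Y_0$. This is a light cover of order $m$, with $w=0$. Lemma 6.2 divides the indices into $B\le e^{b'N}$ groups. Choose a leader in each group.

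For each other index $l$, take a $\gamma$-link from the orbit segment of its leader to that of $y_l$. Apply $\Psi$ and interpolate, obtaining paths $P_0,\dots,P_{N-1}$. Interpolating the corresponding tracks of $A$, and correcting their ends linearly, gives homotopies from $gP_i$ to $P_{i+1}$. They are stationary at $s=0,1$, and their tracks are close to tracks of $A$. Give $gP_{N-1}$ the stationary homotopy. The errors just described, and the diameters of $P_0$ and $gP_{N-1}$, tend to zero with $\gamma$, uniformly in $N$.

Apply Lemma 4.2 to all these homotopies together with those in \eqref{net}, marking the tuples $(P_i(0))_i$ and $(P_i(1))_i$. For small $\gamma$, the relation $\TT\circ\TT$ lies in an arbitrarily small neighborhood of $E$. So we obtain a $\mu$-adapted $g'$ with a light cover of order $m$. In this cover, each of the first $m$ cells is joined to its leader's cell by a path of $\rho'$-chains of width less than $\rho'/20$. The cells of one group, together with thin neighborhoods of these paths, form a single $(\rho',N)$-cell. Give these $B$ cells weight $0$, and give the cell of index $\ell>m$ weight $\ell$.

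The function $w$ is upper semicontinuous and all its invariant integrals are less than $1$. Taking limits of empirical measures shows that, for large $k$,
\[
\sum_{0\le i<kN}w(g'^ix)\le kN\qquad\text{for all }x\in K(g').
\]
Hence each $x$ has a phase $0\le a<N$ with $\sum_{0\le j<k}w(g'^{a+jN}x)\le k$. The number of sequences of $k$ cells of total weight at most $k$ is at most
\[
e^k\Bigl(B+\sum_{\ell\ge1}e^{-\ell}\Bigr)^k\le e^k(B+1)^k.
\]
Take products of these cells, using a fixed finite cover by $(\rho',1)$-cells at the remaining $N$ times. Then the orbit segments of length $(k+1)N$ in $K(g')$ are covered by $O(e^k(B+1)^k)$ cells. By \eqref{room}, $g'$ has $\mathsf P(\rho')$.
\end{proof}

\begin{proof}[Proof of Proposition 1.2]
Choose $V$ as in \eqref{iso}, containing the $\epsilon$-neighborhood of $\Lambda$. Choose $\rho$ so that Lemma 2.1 applies, with this $\epsilon$, to all near-homeomorphisms within $7\omega(\rho)$ of $f$. Let $\UU$ be a finite cover of $M$ by $(\rho,1)$-cells of $f$, and let $b>h_{top}(f|_\Lambda,\UU)$. Products of members of $\UU$ verify the hypothesis of Lemma 6.3. Let $u$ be the resulting map, and let $h:\OO(u)\to M$ be given by Lemma 2.1. Then $h^{-1}\Lambda\subset V^\Z$.

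Fix $\eta>0$, and let $\theta_1$ be given by Lemma 6.1. Choose $R$ and $\theta_2$ so that two orbits of $u$ that are $\theta_2$-close on $[-R,R]$ have $\theta_1$-close images under $h$. Take a small $\theta$ for which $\mathsf Q(\theta)$ holds, with $1/\theta>2R+3$. Since $u$ is continuous and onto, every window of length $2R+3$ in a tuple of a $\theta$-link is $\theta_2/3$-close to a segment of an element of $\OO(u)$.

Suppose that $x,x'\in h^{-1}\Lambda$ belong to one class. Apply $h$ to the orbits approximating these windows, using shifts of $x$ and $x'$ for the first and last tuples. On the times $R<i<L-R-1$, we obtain $\theta_1$-chains of $f$ satisfying the hypotheses of Lemma 6.1. Hence $d(f^ihx,f^ihx')<\eta$ at all these times.

Since $h$ is onto, $\Lambda$ is covered by at most $e^{bL}$ sets whose first $L-2R-2$ iterates have diameter at most $\eta$. Such covering numbers are submultiplicative, so their growth rate is at most $bL/(L-2R-2)$. Letting $\theta\to0$, so that $L\to\infty$, and then $\eta\to0$, gives $h_{top}(f|_\Lambda)\le b$. As $b>h_{top}(f|_\Lambda,\UU)$ was arbitrary, the proof is complete.
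\end{proof}

\section{Proof of Theorem 1.1, Corollary 1.1, and Corollary 1.2}

Let $f$ be topologically stable, and let $\Lambda$ and $\UU$ be as in Proposition 1.2. Put $h_0=h_{top}(f|_\Lambda)<\infty$. Choose $c>0$ so that every open ball of radius $6c$ lies in a member of $\UU$. For a nonempty closed invariant set $\Gamma\subset\Lambda$, let $h(\Gamma,a)$ be the upper exponential growth rate of the maximal number of orbit segments in $\Gamma$ at mutual distance at least $a$. Then $h_{top}(f|_\Gamma,\UU)\le h(\Gamma,6c)$.

The next two lemmas adapt the entropy drop and ``no diamonds'' arguments of symbolic dynamics \cite[\S4.4, \S8.1]{LM}. Related links between shadowing and small-scale entropy appear in \cite{ACCV,K2}.

\begin{lem}
If $\Gamma\ne\Lambda$, then $h(\Gamma,a)<h_0$ for every $a>0$.
\end{lem}

\begin{proof}
Take $z\in\Lambda\setminus\Gamma$ and $0<4\epsilon<\min\{a,d(z,\Gamma)\}$. Choose $\theta$ so that $\theta$-chains in $\Lambda$ are $\epsilon$-shadowed in $\Lambda$. By chain transitivity and compactness, taking a common multiple of finitely many lengths, there is $R$ such that every point of $\Lambda$ starts a $\theta$-cycle of length $R$ through $z$.

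Let $L$ be a multiple of $R$. Divide an orbit segment of length $kL$ in $\Gamma$ into $k$ blocks. In each block, insert one cycle at one of the $L/R$ positions divisible by $R$. Two different choices of positions are distinguished at a time when one chain is at $z$ and the other is in $\Gamma$. For equal choices, $a$-separated segments give $a$-separated chains. Shadowing yields
\[
h_0\ge\frac{Lh(\Gamma,a)+\log(L/R)}{L+R},
\]
and the right side exceeds $h(\Gamma,a)$ for large $L$.
\end{proof}

\begin{lem}
For every $\eta>0$, there is $\theta>0$ with the following property. If $x,y\in\Lambda$ satisfy $d(f^ix,f^iy)\le c$ for $0\le i\le N$, and $d(f^ix,f^iy)<\theta$ for $i=0,N$, then $d(f^ix,f^iy)\le\eta$ for $0\le i\le N$.
\end{lem}

\begin{proof}
We may assume $\eta<c$. Choose $\theta<\eta/4$ so that $2\theta$-chains in $\Lambda$ are $\eta/4$-shadowed in $\Lambda$, and suppose that $x,y$ violate the conclusion. Let
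\[
O=\{z\in\Lambda:d(f^iz,f^ix)<\theta\text{ for }0\le i\le N\},
\]
and let $\Gamma$ be the set of points whose full orbits avoid $O$. Let $B_L$ be the set of points of $\Lambda$ that do not visit $O$ at the times $0\le i<L-N$. Write $\UU^L=\bigvee_{0\le i<L}f^{-i}\UU$.

There is $h_1<h_0$ such that, for large $L$, at most $e^{h_1L}$ members of $\UU^L$ cover $B_L$. Indeed, if $\Gamma$ is empty, then so is $B_L$ for large $L$. Otherwise, Lemma 7.1 gives $L_0$ and a cover of $\Gamma$ by fewer than $e^{h_0L_0}$ members of $\UU^{L_0}$. An orbit segment avoiding $O$ stays in their union except within a bounded time of its ends, which proves the claim.

The whole of $\Lambda$ is covered by $e^{(h_0+o(1))L}$ members of $\UU^L$. Consider the points $z$ with $f^{jL}z\in B_L$ for at least half of the indices $0\le j<k$. For a fixed large $L$ and all $k$, they are covered by at most
\[
2^ke^{(h_1+h_0+o(1))kL/2}\le\tfrac12e^{h_0kL}
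\]
members of $\UU^{kL}$. By Proposition 1.2 and subadditivity, covering $\Lambda$ requires at least $e^{h_0kL}$ members. So the remaining points provide at least $\frac12e^{h_0kL}$ orbit segments of length $kL$ that are $6c$-separated.

Each of these segments contains, in at least $k/2$ different blocks, a visit to $O$ together with the next $N$ iterates. At one such visit in each of these blocks, we may either keep the segment or substitute $y,\dots,f^{N-1}y$. The results are $2\theta$-chains. Different choices for one segment are more than $\eta-\theta$ apart. Chains from different segments are at least $6c-2(c+\theta)$ apart. Their shadowing orbits are therefore $\eta/4$-separated. This gives $h_0\ge h_0+(\log2)/(2L)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
By Lemma 2.2, Proposition 1.1, and \eqref{iso}, it remains to prove expansiveness on $\Lambda$. Lemma 7.2 has two consequences.
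\begin{itemize}
\item[(a)] Two points of $\Lambda$ with $d_\infty\le c$ that are asymptotic in both time directions are equal.
\item[(b)] For each $a>0$, there is a bound on the cardinality of subsets of $\Lambda$ whose distinct points satisfy $a<d_\infty\le c$.
\end{itemize}
For (b), take a finite subset and a time interval on which all its pairs separate by more than $a$. By Lemma 7.2, its points are determined by the atoms of a fixed fine partition that they occupy at the two ends.

Let $\epsilon<c/9$ be so small that $V$ contains the closed $4\epsilon$-neighborhood of $\Lambda$. We claim that there are $0<a<\epsilon$ and a surjection $\kappa:\Lambda\to\Lambda$ with
\begin{equation}\label{collapse}
d_\infty(\kappa x,x)\le4\epsilon,\qquad d_\infty(x,y)\le a\ \Longrightarrow\ \kappa x=\kappa y.
\end{equation}
Take $\rho$ from Lemma 2.2. Choose $a<\epsilon$ so that every sequence $3a$-close to an orbit is a $\rho$-chain. Let $F$ be a finite $a$-dense set, and let $r:\Sigma_F(\rho)\to M$ be given by that lemma. Call $\xi\in F^\Z$ a code for $x\in\Lambda$ if $d(\xi_i,f^ix)<3a$ for all $i$. Then $d_\infty(r\xi,x)\le4\epsilon$, so $r\xi\in\Lambda$ by \eqref{iso}.

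If two codes for $x$ differ in finitely many places, their images are doubly asymptotic, and hence equal by (a). Any coordinatewise mixture of two codes for $x$ is again a code. So, by continuity of $r$, all codes for $x$ have the same image, which we call $\kappa x$. Two points with $d_\infty\le a$ share a code, and \eqref{collapse} follows.

The map $\kappa$ commutes with $f$. It is continuous, since any limit of $a$-accurate codes for points tending to $x$ is a code for $x$. Finally,
\[
h(\kappa\Lambda,c)\ge h(\Lambda,6c)\ge h_0,
\]
so $\kappa\Lambda=\Lambda$ by Lemma 7.1. This proves the claim.

Let $m(t)$ be the supremum of the cardinalities of subsets of $\Lambda$ of $d_\infty$-diameter at most $t$. Given a subset of diameter at most $\epsilon$, choose one $\kappa$-preimage of each point. By \eqref{collapse}, distinct chosen points satisfy $a<d_\infty\le9\epsilon$. Hence $m(\epsilon)$ is finite by (b). Being monotone and integer-valued, $m(t)$ equals a constant $m$ for all $0<t\le t_0$.

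Now apply the claim with $9\epsilon\le t_0$, and take a set $C$ of $m$ points with diameter at most the resulting $a$. The set $C\cup\kappa^{-1}C$ has diameter at most $9\epsilon$, so it equals $C$. Since $\kappa$ is onto, $C\subset\kappa C$. But $\kappa C$ is a single point by \eqref{collapse}. Therefore $m=1$, and $f$ is expansive on $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary 1.1]
The restriction $f|_{\Omega(f)}$ is expansive and has the shadowing property. It thus has finite entropy, finitely many periodic points of each period, and Markov partitions \cite{AH}. It also carries all periodic points and all the entropy of $f$. If $h,h'$ are two semiconjugacies from $g$ within $\epsilon$ of the identity, and $x\in CR(g)$, then $hx,h'x\in CR(f)=\Omega(f)$ and $d_\infty(hx,h'x)\le2\epsilon$. For small $\epsilon$, these points coincide.
\end{proof}

\begin{proof}[Proof of Corollary 1.2]
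Theorem 1.1 and Lemma 2.2 give (1)$\Rightarrow$(2), and Walters' theorem \cite{W2} gives the converse. The same equivalence applies to $f^k$, because $CR(f^k)=CR(f)$. Condition (2) holds for $f$ if and only if it holds for $f^k$.
\end{proof}

\begin{thebibliography}{ACCV}
\bibitem[An]{An} F. D. Ancel, An alternative proof of M. Brown's theorem on inverse sequences of near homeomorphisms, Lecture Notes in Math. 1283, Springer, 1987, 1--2.
\bibitem[AH]{AH} N. Aoki and K. Hiraide, \emph{Topological Theory of Dynamical Systems}, North-Holland, 1994.
\bibitem[ACCV]{ACCV} A. Artigue, B. Carvalho, W. Cordeiro, and J. Vieitez, Countably and entropy expansive homeomorphisms with the shadowing property, arXiv:1906.08831.
\bibitem[BM]{BM} M. Barge and J. Martin, The construction of global attractors, Proc. Amer. Math. Soc. 110 (1990), 523--525.
\bibitem[B]{B} M. Brown, Some applications of an approximation theorem for inverse limits, Proc. Amer. Math. Soc. 11 (1960), 478--483.
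\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-Manifolds}, Princeton Univ. Press, 1990.
\bibitem[FNOP]{FNOP} S. Friedl, M. Nagel, P. Orson, and M. Powell, A survey of the foundations of four-manifold theory in the topological category, arXiv:1910.07372.
\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton Univ. Press, 1941.
\bibitem[H]{H} M. Hurley, Consequences of topological stability, J. Differential Equations 54 (1984), 60--72.
\bibitem[K]{K} N. Kawaguchi, On the topological stability and shadowing in zero-dimensional spaces, arXiv:1805.10098.
\bibitem[K2]{K2} N. Kawaguchi, Some results on shadowing and local entropy properties of dynamical systems, arXiv:2309.13290.
\bibitem[Ki]{Ki} R. C. Kirby, Stable homeomorphisms and the annulus conjecture, Ann. of Math. 89 (1969), 575--582.
\bibitem[LM]{LM} D. Lind and B. Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge Univ. Press, 1995.
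\bibitem[LW]{LW} E. Lindenstrauss and B. Weiss, Mean topological dimension, Israel J. Math. 115 (2000), 1--24.
\bibitem[Mo]{Mo} K. Moriyasu, The topological stability of diffeomorphisms, Nagoya Math. J. 123 (1991), 91--102.
\bibitem[N]{N} Z. Nitecki, On semi-stability for diffeomorphisms, Invent. Math. 14 (1971), 83--122.
\bibitem[Q1]{Q1} F. Quinn, Ends of maps. III: Dimensions 4 and 5, J. Differential Geom. 17 (1982), 503--521.
\bibitem[Q2]{Q2} F. Quinn, Topological transversality holds in all dimensions, Bull. Amer. Math. Soc. 18 (1988), 145--148.
\bibitem[W1]{W1} P. Walters, Anosov diffeomorphisms are topologically stable, Topology 9 (1970), 71--78.
\bibitem[W2]{W2} P. Walters, On the pseudo orbit tracing property and its relationship to stability, Lecture Notes in Math. 668, Springer, 1978, 231--244.
\bibitem[Y]{Y} K. Yano, Topologically stable homeomorphisms of the circle, Nagoya Math. J. 79 (1980), 145--149.
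\end{thebibliography}

\end{document}
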